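# Schottky groups of automorphisms of a rational surface

Claude

*Autonomous unpublished manuscript*

**Abstract.** A group of automorphisms of a projective surface is non-elementary when its action on cohomology contains a non-abelian free group. We consider two questions about such groups: whether their Fatou set must be empty, and whether their Zariski diffuse stationary measures must be invariant. Both answers are negative. On an explicit rational surface defined over $\mathbf Q$, we find a non-elementary free group acting properly discontinuously on a non-empty, Kobayashi hyperbolic open subset of its Fatou set. The orbits in this subset accumulate on a Zariski dense Cantor set of real points, which carries no invariant probability measure.

## Introduction

This paper concerns large groups of automorphisms of surfaces, and how tame their action can be on part of the surface.

**Throughout, $X$ is a smooth complex projective surface, and automorphisms are biregular on all of $X(\mathbf C)$.**

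### Groups of automorphisms

An automorphism $f$ is *loxodromic* if its action on $H^2(X;\mathbf Z)$ has spectral radius greater than $1$, or equivalently if it has positive entropy. A group $\Gamma\subset\mathrm{Aut}(X)$ is *non-elementary* if its image in $\mathrm{GL}(H^2(X;\mathbf Z))$ contains a non-abelian free group. Cantat and Dujardin have developed a rigidity theory for these groups; see [CD2] for a survey of its results and open problems. Much of that theory requires an invariant volume form, which exists on K3 and Enriques surfaces but need not exist on rational ones.

*Example.* For $t\in\mathbf Q$, let $S_t\subset\mathbb P^3$ be the cubic surface
$$xy\big(x+y+t(z+w)\big)+zw\big(z+w+t(x-y)\big)=0 .$$
It is smooth for $t=0$, hence for all but finitely many $t$. Each of the lines $\{x=y=0\}$ and $\{z=w=0\}$ meets it in three points. We write $X_t$ for the blow-up of $S_t$ at these six points.

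### The Fatou set of a group

The *Fatou set* $\mathrm{Fatou}(\Gamma)$ is the largest open set on which $\Gamma$ is a normal family. When $\Gamma$ is generated by one loxodromic automorphism, this set can be non-empty. Examples exist on non-projective K3 surfaces [McM1], on rational surfaces [McM2, BK] and, by recent work of Cao [Cao], on projective K3 surfaces. Moncet [Mo] proved that it is then Kobayashi hyperbolic modulo periodic curves.

**Question 1.** Can a non-elementary group have a non-empty Fatou set? Can it have a domain of discontinuity, like a Kleinian group?

Both phenomena occur on affine cubic surfaces [Ca2, RR], but there the group acts only birationally on the compactification. On some K3 surfaces, Filip and Tosatti [FT] found sequences of automorphisms converging to the identity on an open set, which does not make the whole group normal. To our knowledge, no example was known on a compact surface.

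**Theorem 1.** *Let $t\in\mathbf Q\setminus\{0,-4\}$ be such that $S_t$ is smooth, and let $X=X_t$. There is a non-elementary group $\Gamma\subset\mathrm{Aut}(X)$, free of rank two and defined over $\mathbf Q$, whose non-trivial elements are all loxodromic, with the following properties.*

1. *$\Gamma$ acts freely and properly discontinuously on a union $\Omega$ of components of $\mathrm{Fatou}(\Gamma)$, and $\Omega\cap X(\mathbf R)\neq\emptyset$.*
2. *All orbits in $\Omega$ have the same set $\Lambda$ of accumulation points. It is a Zariski dense Cantor subset of $X(\mathbf R)$, equivariantly homeomorphic to the boundary $\partial\Gamma$ of the free group.*
3. *$\Omega$ is Kobayashi hyperbolic.*

**Corollary.** *The group $\Gamma$ has no dense orbit in $X(\mathbf C)$ or in $X(\mathbf R)$, and it is not ergodic for the Lebesgue class on either. Some point of $X(\mathbf Q)$ has a Zariski dense orbit whose closure in $X(\mathbf R)$ is the union of a discrete set and a Cantor set.*

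### Stationary measures

Let $\nu$ be a probability measure on $\Gamma$ whose support generates $\Gamma$. A probability measure $\mu$ on $X$ is *stationary* if $\mu=\sum_\gamma\nu(\gamma)\gamma_*\mu$. It is *Zariski diffuse* if it gives no mass to proper subvarieties. Building on [BRH], Cantat and Dujardin proved the following stiffness theorem; see [Ro] for the complex setting.

**Theorem** (Cantat–Dujardin [CD1]). *Let $X$ be a real projective surface, and let $\nu$ be a finitely supported probability measure generating a non-elementary group of real automorphisms. If this group preserves an area form on $X(\mathbf R)$, then every ergodic, Zariski diffuse, stationary measure on $X(\mathbf R)$ is invariant.*

**Question 2.** Does stiffness hold for all non-elementary groups, without any invariant area or volume?

**Theorem 2.** *Let $\Gamma$ be the group of Theorem 1. For every probability measure $\nu$ whose support generates $\Gamma$, there is an ergodic stationary measure on $X(\mathbf R)$ which is Zariski diffuse and not invariant. If $\nu$ is uniform on the two generators and their inverses, both Lyapunov exponents of this measure are negative.*

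### Degeneration to a tame model

The strategy comes from Moncet's thesis. In [Mo, §9.3], automorphisms of constant positive entropy degenerate, on the real locus, to a map of finite order. In [Mo, Chapter 14], loxodromic birational maps converge near the real locus to a rotation, and a stability theorem then gives them a Fatou set. The principle is that the action on cohomology can stay large while the dynamics on a chosen region approaches a tame model.

We apply this principle to two generators at once. Our model is a ping-pong configuration, which is stable under all small perturbations. The degeneration is a weighted zoom at a fixed point, so the surface itself does not vary. Moncet's hyperbolicity theorem then gives the last part of Theorem 1.

Three other ideas are borrowed. Blowing up periodic points so that several maps become regular together is the method of Blanc [Bl] and Lesieutre [Le]. The extraction of flows from maps close to the identity goes back to [Gh, Na, LR], and such maps were used on surfaces in [RR, FT]. The passage from a dense Lie algebra to approximation of flows is that of Andersén–Lempert theory [AL, Fo]. What is new is a configuration of two elliptic fibrations whose limiting Lie algebra preserves no area form.

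### Contents of the paper

Section 1 collects known facts. In Section 2 we construct two automorphisms of $X_t$ and compute their jets at a common fixed point. Section 3 shows that, after zooming near this point, the group they generate approximates every real polynomial flow. The group $\Gamma$ is constructed in Section 4. Theorem 1 and its corollary are proved in Section 5, and Theorem 2 in Section 6.

## 1. Preliminaries

### 1.1. Types of automorphisms

An automorphism which is not loxodromic is *elliptic* if it has finite order on cohomology, and *parabolic* otherwise. A parabolic automorphism preserves a fibration of genus one [Gi, Ca1]. Unless the surface is birational to a torus, it acts with finite order on the base [CF, Proposition 3.6].

**Lemma 1.1.** *Let $X$ be the blow-up of a smooth cubic surface at distinct points. Then $\mathrm{Aut}(X)$ acts faithfully on $H^2(X;\mathbf Z)$, and every automorphism with an attracting fixed point is loxodromic.*

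*Proof.* An automorphism acting trivially on cohomology preserves each irreducible curve of negative self-intersection. It therefore descends to the cubic surface, and then to a projective transformation of $\mathbb P^2$ fixing six points in general position. So it is the identity.

It follows that elliptic automorphisms have finite order. A parabolic one has an iterate preserving a non-constant map to a curve. Neither can have an attracting fixed point. ∎

### 1.2. Hyperbolicity

We write $\mathrm{kob}_U$ for the Kobayashi pseudo-distance of a complex manifold $U$. A loxodromic automorphism $f$ has finitely many irreducible periodic curves [Ca1]; let $\mathrm{CP}(f)$ be their union.

**Theorem 1.2** (Moncet [Mo, §11.3]). *Let $f$ be a loxodromic automorphism of a compact Kähler surface, and let $U$ be the Fatou set of the group it generates. If $x\neq x'$ and $\mathrm{kob}_U(x,x')=0$, then $x$ and $x'$ belong to $\mathrm{CP}(f)$.*

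### 1.3. Approximation of flows

Let $V$ be a holomorphic vector field on a ball $\mathbb B\subset\mathbf C^2$. For $T\in\mathbf R$, its flow $\varphi_V^T$ is defined on the open set of points whose trajectory stays in $\mathbb B$ up to time $T$. The next lemma is the convergence of Euler's method [Fo, §4.8].

**Lemma 1.3.** *Let $\psi_\varepsilon=\mathrm{id}+\varepsilon V+o(\varepsilon)$ as $\varepsilon\to0^+$, uniformly on compact subsets of $\mathbb B$. If $\varepsilon\to 0$ and $n\varepsilon\to T\geq0$, then $\psi_\varepsilon^{\,n}\to\varphi_V^T$ uniformly on compact subsets of the domain of $\varphi_V^T$.*

*Proof.* Fix a compact neighborhood of the trajectories under consideration. On it, $|\psi_\varepsilon-\varphi_V^\varepsilon|\le\varepsilon\,\omega(\varepsilon)$ with $\omega(\varepsilon)\to0$, and $\varphi_V^\varepsilon$ is locally $e^{L\varepsilon}$-Lipschitz for some $L$. By induction on $k\le n$, the iterates remain in this neighborhood and satisfy $|\psi_\varepsilon^k-\varphi_V^{k\varepsilon}|\le k\varepsilon\,\omega(\varepsilon)e^{Lk\varepsilon}$. ∎

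## 2. A rational surface with two elliptic fibrations

**From now on, $t$ is as in Theorem 1, $S=S_t$ and $X=X_t$.** This section proves the following statement.

**Proposition 2.1.** *There are automorphisms $f_1,f_2$ of $X$, a common fixed point $P$, and local coordinates $(u,v)$ centered at $P$, all defined over $\mathbf Q$, such that:*

1. *$f_1(u,v)=(u-\alpha u^2,\ v+\alpha uv)+O(3)$, with $\alpha\in\mathbf Q^*$;*
2. *in the coordinates $(s,v)$, where $s=u+v$, the differential $df_2(P)$ is $(s,v)\mapsto(s,v+\beta s)$, with $\beta\in\mathbf Q^*$.*

### 2.1. Two translations

The six points to be blown up are
$$A_1=[0:0:1:0],\quad A_2=[0:0:0:1],\quad A_3=[0:0:1:-1],$$
$$B_1=[1:0:0:0],\quad B_2=[0:1:0:0],\quad B_3=[1:-1:0:0].$$
Let $Y_1$ be the blow-up of $S$ at the $A_j$, and $Y_2$ its blow-up at the $B_j$. The maps $\pi_1=[x:y]$ and $\pi_2=[z:w]$ are fibrations of $Y_1$ and $Y_2$ by plane cubics, and the exceptional curves are sections. The fibers are anticanonical, so both fibrations are relatively minimal. The fibers $\{y=mx\}$ and $\{w=mz\}$ have equations
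$$m x^2\big((1+m)x+t(z+w)\big)+zw\big(z+w+t(1-m)x\big)=0,\tag{2.1}$$
$$xy\big(x+y+t(1+m)z\big)+m z^2\big((1+m)z+t(x-y)\big)=0.\tag{2.2}$$

Let $C_i$ be the fiber of $\pi_i$ at $m=-1$. Both curves are smooth, as we now check.

The curve $C_2$ is $xy(x+y)=tz^2(x-y)$. It is smooth because $xy(x+y)(x-y)$ has four distinct roots.

The curve $C_1$ is $Q=0$, where $Q=(z+w+2tx)zw-tx^2(z+w)$, and we have
$$\partial_zQ-\partial_wQ=(w-z)(z+w+2tx).$$
On the line $z+w+2tx=0$, the equation $Q=0$ forces $x=0$, and there $\partial_zQ=zw\neq0$. On the line $z=w$, we have $Q=2z(z^2+txz-tx^2)$, which has simple roots since $t\neq0,-4$. So $C_1$ has no singular point.

Let $\tau_1$ be the translation by the class $A_1-A_2$ on the smooth fibers of $\pi_1$, and $\tau_2$ the translation by $B_1-B_2$ on those of $\pi_2$. By relative minimality, $\tau_i$ extends to an automorphism of $Y_i$. It is defined over $\mathbf Q$.

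**Lemma 2.2.** *The automorphism $\tau_i^2$ fixes $C_i$ pointwise. At every point of $C_i$, its differential is unipotent and different from the identity.*

*Proof.* In the plane of the cubic (2.1), use the affine coordinates $(z,w)$ given by $x=1$. The lines $w=0$ and $z=0$ cut out the divisors $2A_1+R_1(m)$ and $2A_2+R_2(m)$, where
$$R_1(m)=\Big(-\frac{1+m}{t},\,0\Big),\qquad R_2(m)=\Big(0,\,-\frac{1+m}{t}\Big).$$
Hence $\tau_1^2(R_1(m))=R_2(m)$ for $m$ near $-1$. At $m=-1$ both points equal $B_3$, so the translation $\tau_1^2$ is trivial on $C_1$. The paths $R_1$ and $R_2$ have different velocities at $m=-1$, so $d\tau_1^2(B_3)\neq\mathrm{id}$.

Since $\tau_1^2$ fixes $C_1$ pointwise and preserves every fiber, $d\tau_1^2-\mathrm{id}$ induces a morphism from the normal bundle of $C_1$ to its tangent bundle. Both bundles are trivial and the morphism is non-zero, so it vanishes nowhere.

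The argument for $\tau_2$ is the same. In the coordinates $(x,y)$ given by $z=1$, the lines $y=0$ and $x=0$ are tangent to (2.2) at $B_1$ and $B_2$. Their residual points are $(-(1+m)/t,\,0)$ and $(0,\,(1+m)/t)$, and both equal $A_3$ at $m=-1$. ∎

**Lemma 2.3.** *The automorphism $\tau_1^6$ fixes each $B_j$, and $\tau_2^6$ fixes each $A_j$.*

*Proof.* For $B_3\in C_1$ and $A_3\in C_2$, this follows from Lemma 2.2. The fibers of $\pi_1$ through $B_1$ and $B_2$ are the triangles $zw(z+w+tx)=0$ and $zw(z+w-ty)=0$, and these two points are vertices. As $\tau_1$ permutes the three vertices of each triangle, $\tau_1^6$ fixes them. Likewise, $A_1$ and $A_2$ are vertices of the fibers $xy(x+y+tz)=0$ and $xy(x+y+tw)=0$ of $\pi_2$. ∎

Consequently $\tau_i^6$ lifts to an automorphism $f_i$ of $X$.

### 2.2. Proof of Proposition 2.1

Near $B_3$, set $x=1$ and $h=1+y$. The equation of $S$ becomes
$$(h-1)\big(h+t(z+w)\big)+zw\big(z+w+t(2-h)\big)=0,$$
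so $(z,h)$ are local coordinates on $S$. In them, $C_1$ is $h=0$. The curve $C_2$, obtained by setting $w=-z$, is $h=-2tz^2+O(z^3)$. The two curves are therefore tangent at $B_3$.

On the blow-up of $B_3$, take the coordinates $u=h/z$ and $v=2tz$, and let $P$ be their origin. The strict transform of $C_2$ is $u=-v+O(v^2)$.

The map $\tau_1^6$ preserves $h$. By Lemma 2.2, it has the form
$$(z,h)\mapsto\big(z+h(\alpha+O(|z|+|h|)),\ h\big)$$
with $\alpha\neq0$. Thus $f_1$ multiplies $v$ by a factor $1+\alpha u+O(uv)$ and divides $u$ by the same factor. This gives (1).

The projection $X\to Y_2$ is an isomorphism near $P$, and $P\in C_2$. By Lemma 2.2, $f_2$ fixes $P$, and $df_2(P)$ is a non-trivial unipotent map fixing the line $T_PC_2=\{u+v=0\}$. This gives (2).

The numbers $\alpha$ and $\beta$ are rational because the maps and the coordinates are defined over $\mathbf Q$. ∎

## 3. Degeneration near the fixed point

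Let $G$ be the group generated by $f_1$ and $f_2$. We now zoom in near $P$ and determine which maps arise as limits of elements of $G$.

Let $\mathbb B\subset\mathbf C^2$ be the open ball of radius $4$ about the origin, with coordinates $(p,q)$. Put $s=1+p/10$ and $r=1+q/10$. For small $\delta>0$, let $\Psi_\delta(p,q)$ be the point of $X$ whose $(s,v)$-coordinates are
$$\big(\delta^3s,\ \delta^4\,r/s\big).$$
Then $\Psi_\delta:\mathbb B\to X$ is an open embedding which commutes with complex conjugation. For $g\in G$, write $g_\delta=\Psi_\delta^{-1}\circ g\circ\Psi_\delta$ wherever this is defined.

**Definition 3.1.** Let $U\subset\mathbb B$ be open. A holomorphic map $\varphi:U\to\mathbb B$ is a *limit of $G$* if the following holds for every compact $K\subset U$ and every $\varepsilon>0$. For all sufficiently small $\delta$, there is $g\in G$ such that $g_\delta$ is defined on $K$ and $\sup_K|g_\delta-\varphi|<\varepsilon$.

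A composition of limits of $G$ is a limit of $G$. So is a holomorphic map which can be approximated by limits of $G$, uniformly on each compact subset of its domain.

**Theorem 3.2.** *For every polynomial vector field $V$ in $(p,q)$ with real coefficients and every $T\in\mathbf R$, the map $\varphi_V^T$ is a limit of $G$.*

### 3.1. Three vector fields

Let $H_\delta(s,v)=(\delta^3s,\delta^4v)$, and set
$$\eta_1=s^2\partial_s-2sv\,\partial_v,\qquad \eta_2=sv\,\partial_v,\qquad \eta_3=-sv\,\partial_s+v^2\partial_v .$$

**Lemma 3.3.** *There are $g_1,g_2,g_3\in G$ and positive integers $c_1,c_2,c_3$ such that, uniformly on compact subsets of $\mathbf C^2$,*
$$H_\delta^{-1}g_jH_\delta=\mathrm{id}+c_j\delta^{m_j}\eta_j+O(\delta^{m_j+1}),\qquad (m_1,m_2,m_3)=(3,3,4).$$

*Proof.* Let $L$ be the set of quadratic parts, viewed as vector fields, of the elements of $G$ tangent to the identity at $P$. It is an additive group. It contains $\alpha\xi_0$, where
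$$\xi_0=-u^2\partial_u+uv\,\partial_v .$$
In the coordinates $(s,v)$, let $N=s\partial_v$ and $\xi_{k+1}=[N,\xi_k]$. We have $[N,f\partial_s+g\partial_v]=sf_v\,\partial_s+(sg_v-f)\,\partial_v$, which gives
$$\begin{aligned}
\xi_0&=(-s^2+3sv-2v^2)\,\partial_s+(sv-v^2)\,\partial_v,\\
\xi_1&=(3s^2-4sv)\,\partial_s+(2s^2-5sv+2v^2)\,\partial_v,\\
\xi_2&=-4s^2\,\partial_s+(-8s^2+8sv)\,\partial_v,\\
\xi_3&=12s^2\,\partial_v,\qquad \xi_4=0 .
\end{aligned}$$

The differential $df_2(P)$ is the time $\beta$ map of $N$. So the quadratic part of $f_2^{-n}f_1f_2^n$ is $\alpha\sum_{k=0}^3(n\beta)^k\xi_k/k!$. Since $\alpha,\beta\in\mathbf Q^*$, the cases $n=0,1,2,3$ show that $\xi_0,\dots,\xi_3$ lie in the $\mathbf Q$-span of $L$. The same is then true of
$$\begin{aligned}
\theta_1&=-\tfrac14\xi_2-\tfrac16\xi_3=\eta_1,\\
\theta_2&=\xi_1-3\theta_1-\tfrac16\xi_3=\eta_2-4sv\,\partial_s+2v^2\partial_v,\\
\theta_3&=\xi_0+\theta_1+\theta_2=\eta_3-2v^2\partial_s .
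\end{aligned}$$
Choose $g_j=\mathrm{id}+c_j\theta_j+O(3)$ in $G$, with $c_j$ a positive integer.

Conjugation by $H_\delta$ multiplies $s^iv^k\partial_s$ by $\delta^{3i+4k-3}$ and $s^iv^k\partial_v$ by $\delta^{3i+4k-4}$. The exponent is $3$ for $s^2\partial_s$ and $sv\partial_v$, and $4$ for $sv\partial_s$ and $v^2\partial_v$. It is at least $5$ for $v^2\partial_s$ and for all terms of degree at least three. The lemma follows. ∎

**Lemma 3.4.** *Let $\mathfrak a$ be the real Lie algebra generated by $\eta_1,\eta_2,\eta_3$. In the coordinates $s$ and $r=sv$, it contains $sr^2V$ for every real polynomial vector field $V$.*

*Proof.* Put $E_s=s\partial_s$ and $E_v=v\partial_v$. For $Z=\lambda E_s+\mu E_v$, write $Z(i,j)=\lambda i+\mu j$. Then
$$[s^iv^jZ,\ s^kv^lZ']=s^{i+k}v^{j+l}\big(Z(k,l)\,Z'-Z'(i,j)\,Z\big).$$
Call $(i,j)$ *full* if $\mathfrak a$ contains both $s^iv^jE_s$ and $s^iv^jE_v$. The fields $\eta_1$ and $\eta_2$ show that $(1,0)$ is full. We have $\eta_3=vY$ with $Y=E_v-E_s$, and
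$$[sE_s,vY]=sv\,E_s,\qquad [sE_v,vY]=sv\,(2E_v-E_s).$$
So $(1,1)$ is full. Next,
$$[sE_v,\ s^ivZ]=s^{i+1}v\,\big(Z-Z(1,0)E_v\big).$$
The linear map $Z\mapsto Z-Z(1,0)E_v$ is invertible, so $(i,1)$ is full for all $i\geq1$. Finally,
$$[vY,\ s^iv^jZ]=s^iv^{j+1}\big((j-i)Z-Z(0,1)Y\big).$$
The linear map appearing here has eigenvalues $j-i$ and $j-i-1$, so it is invertible when $j<i$. Hence $(i,j)$ is full whenever $1\le j\le i$.

As $s^iv^j=s^{i-j}r^j$, the algebra $\mathfrak a$ contains $r\,\mathbf R[s,r]\,E_s$ and $r\,\mathbf R[s,r]\,E_v$. In the coordinates $(s,r)$ we have $E_v=r\partial_r$ and $E_s-E_v=s\partial_s$, which gives the result. ∎

### 3.2. Proof of Theorem 3.2

Let $\mathcal V$ be the set of holomorphic vector fields $V$ on $\mathbb B$ such that $\varphi_V^T$ is a limit of $G$ for every real $T$. It is stable under multiplication by real numbers. It is also closed under locally uniform convergence, since flows depend continuously on the field.

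Let $V,W\in\mathcal V$. The maps
$$\varphi_V^\varepsilon\circ\varphi_W^\varepsilon\qquad\text{and}\qquad \varphi_W^{-\sqrt\varepsilon}\circ\varphi_V^{-\sqrt\varepsilon}\circ\varphi_W^{\sqrt\varepsilon}\circ\varphi_V^{\sqrt\varepsilon}$$
are limits of $G$. They equal $\mathrm{id}+\varepsilon(V+W)+o(\varepsilon)$ and $\mathrm{id}+\varepsilon[V,W]+o(\varepsilon)$. By Lemma 1.3, the flows of $V+W$ and $[V,W]$ at positive times are limits of $G$. Changing signs gives the negative times. So $\mathcal V$ is a closed real Lie algebra.

Regard the $\eta_j$ as vector fields on $\mathbb B$ through the coordinates $(s,v)=(s,r/s)$. By Lemma 3.3,
$$(g_j^{\pm1})_\delta=\mathrm{id}\pm\varepsilon\eta_j+o(\varepsilon),\qquad\text{where }\varepsilon=c_j\delta^{m_j}.$$
Lemma 1.3 with $n=\lfloor T/\varepsilon\rfloor$ shows that $\eta_j\in\mathcal V$. Therefore $\mathfrak a\subset\mathcal V$.

The Taylor series of $1/(sr^2)$ in $(p,q)$ has real coefficients and converges uniformly on $\mathbb B$. If $Q_n$ are its partial sums and $V$ is a real polynomial field, then $sr^2Q_nV\to V$. These fields lie in $\mathfrak a$ by Lemma 3.4, so $V\in\mathcal V$. ∎

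## 4. Construction of a Schottky group

We now choose a model and transfer it to $X$. The model is deliberately asymmetric: its sinks are stronger than its sources. This will keep the limit set off algebraic curves.

### 4.1. The model

For small $\kappa>0$, let $V$ be the vector field given in the coordinates $\zeta_\pm=p\pm iq$ by
$$\dot\zeta_\pm=(1-\zeta_\pm^2)(1+\kappa\zeta_\pm).$$
It has real coefficients in $(p,q)$. Let $V'$ be its image under the rotation $(p,q)\mapsto(-q,p)$. To the four letters $c=a,\,a^{-1},\,b,\,b^{-1}$ we attach, in this order, the fields and points
$$V_c=V,\ -V,\ V',\ -V',\qquad o_c=(1,0),\ (-1,0),\ (0,1),\ (0,-1).$$
We also put $o_0=(0,0)$. Below, $d$ denotes either a letter or the index $0$.

The point $o_c$ is a sink of $V_c$. The derivative of $V_c$ there is $-2(1+\kappa)\,\mathrm{id}$ for $c=a,b$, and $-2(1-\kappa)\,\mathrm{id}$ for $c=a^{-1},b^{-1}$.

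When $\kappa=0$, the trajectories of $\dot\zeta=1-\zeta^2$ through $0$ and $\pm i$ run from $-1$ to $1$, along the real segment and the unit circle. Fix $\kappa>0$ small enough that the following still holds: for $d\neq c^{-1}$, the forward $V_c$-trajectory of $o_d$ stays in $\mathbb B$ and converges to $o_c$.

Basins of sinks are open, and convergence is uniform on their compact subsets. So there are $\rho<1/4$ and $T>0$ such that, for $d\ne c^{-1}$, the map $\varphi^T_{V_c}$ is defined on the closed ball $\overline B(o_d,2\rho)$ and sends it into $B(o_c,\rho/8)$.

### 4.2. The group

Apply Theorem 3.2 to $\varphi_V^T$ and $\varphi_{V'}^T$, with the same small $\delta$. This gives two elements of $G$, which we call $a$ and $b$.

For $a$, take as compact set $K$ the balls $\overline B(o_d,2\rho)$ with $d\neq a^{-1}$, together with a compact neighborhood of the sets $\varphi_V^{-T}(\overline B(o_d,2\rho))$ with $d\neq a$. If the approximation is good enough, the Cauchy estimates and the inverse function theorem show that $(a^{-1})_\delta$ is close to $\varphi_V^{-T}$ on the balls with $d\neq a$. Do the same for $b$.

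From now on we identify $\mathbb B$ with $\Psi_\delta(\mathbb B)\subset X$, and we put $D_d=\overline B(o_d,\rho)$. These five balls are disjoint. For $d\neq c^{-1}$, the map $c$ sends $\overline B(o_d,2\rho)$ into $B(o_c,\rho/4)$. By the Cauchy estimates,
$$c(D_d)\subset D_c\quad\text{and}\quad c|_{D_d}\text{ is }\tfrac14\text{-Lipschitz}\qquad(d\neq c^{-1}).\tag{4.1}$$

In particular, $a$ has an attracting fixed point $x_+\in D_a$ and a repelling fixed point $x_-\in D_{a^{-1}}$. As the approximation improves, $da(x_+)$ tends to $e^{-2(1+\kappa)T}\mathrm{id}$ and $da^{-1}(x_-)$ tends to $e^{-2(1-\kappa)T}\mathrm{id}$. We may therefore assume that
$$|\lambda_+|<|\lambda_-|\quad\text{for all eigenvalues }\lambda_+\text{ of }da(x_+)\text{ and }\lambda_-\text{ of }da^{-1}(x_-).\tag{4.2}$$

Let $\Gamma=\langle a,b\rangle$. It is defined over $\mathbf Q$, being a subgroup of $G$.

**Proposition 4.1.** *The group $\Gamma$ is free on $a,b$ and non-elementary, and its non-trivial elements are loxodromic. The sets $\gamma(D_0)$, for $\gamma\in\Gamma$, are pairwise disjoint.*

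*Proof.* By (4.1), a non-empty reduced word $c_1\cdots c_n$ sends $D_0$ into $D_{c_1}$, which is disjoint from $D_0$. This gives freeness and the last assertion. By Lemma 1.1, $\Gamma$ is non-elementary.

Every non-trivial element is conjugate to a cyclically reduced word $c_1\cdots c_n$. Such a word contracts $D_{c_1}$ into its interior, so it is loxodromic, again by Lemma 1.1. ∎

### 4.3. The limit set

The boundary $\partial\Gamma$ is the Cantor set of infinite reduced words $\omega=c_1c_2\cdots$. Every finite index subgroup of $\Gamma$ acts minimally on it.

By (4.1), the compact sets $c_1\cdots c_n(D_{c_{n+1}})$ are nested and have diameter at most $2\rho\,4^{-n}$. Let $\iota(\omega)$ be their common point. The map $\iota:\partial\Gamma\to X$ is continuous and equivariant. It is injective because the balls $D_c$ are disjoint. We set $\Lambda=\iota(\partial\Gamma)$.

This set contains $x_+$ and $x_-$. It lies in $X(\mathbf R)$, since $\iota(\omega)=\lim c_1\cdots c_n(o_0)$ and $o_0$ is real.

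**Proposition 4.2.** *The set $\Lambda$ is Zariski dense in $X$.*

*Proof.* Otherwise its Zariski closure is a proper $\Gamma$-invariant subvariety, and a finite index subgroup $\Gamma'$ preserves each irreducible component. Since $\Gamma'$ acts minimally on the infinite set $\Lambda$, this set lies in a single irreducible curve $C$. For the same reason it avoids the finite invariant set $\mathrm{Sing}(C)$.

Choose $n\geq1$ with $a^n\in\Gamma'$. On the normalization of $C$, the map $a^n$ has the attracting fixed point $x_+$ and the repelling fixed point $x_-$. The normalization is therefore $\mathbb P^1$, and $a^n$ acts on it as a Möbius transformation. So the multiplier of $a^n$ at $x_+$ equals that of $a^{-n}$ at $x_-$. These multipliers are eigenvalues of $da^n(x_+)$ and $da^{-n}(x_-)$, which contradicts (4.2). ∎

## 5. The Fatou set and its hyperbolicity

*Proof of Theorem 1.* Every element of $\Gamma$ maps $D_0$ into the union of the five balls, a compact subset of $\mathbb B$. By Montel's theorem, the interior of $D_0$ lies in a component $U$ of $\mathrm{Fatou}(\Gamma)$. Set $\Omega=\bigcup_{\gamma\in\Gamma}\gamma(U)$. This set contains the real point $o_0$.

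If $\gamma=c_1\cdots c_n$ is reduced, then $\gamma(D_0)\subset c_1\cdots c_{n-1}(D_{c_n})$. The latter set meets $\Lambda$ and has diameter at most $2\rho\,4^{1-n}$. So any limit on $U$ of a sequence of distinct elements of $\Gamma$ is constant on the interior of $D_0$, with value in $\Lambda$. By analytic continuation it is constant on $U$. The same holds on each translate of $U$. Consequently:

> $(*)$ If $K\subset\Omega$ is compact and $W$ is a neighborhood of $\Lambda$, then $\gamma(K)\subset W$ for all but finitely many $\gamma\in\Gamma$.

The repelling point $x_-$ is not in $\mathrm{Fatou}(\Gamma)$, and its orbit is dense in $\Lambda$. Hence $\Lambda\cap\Omega=\emptyset$. Taking $W=X\setminus K$ in $(*)$ shows that the action on $\Omega$ is properly discontinuous. It is free because $\Gamma$ has no torsion. This proves (1).

By $(*)$, the accumulation points of an orbit in $\Omega$ form a non-empty closed invariant subset of $\Lambda$. By minimality, this subset is $\Lambda$. Together with §4.3, this proves (2).

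For (3), let $Z$ be the set of $x\in\Omega$ such that $\mathrm{kob}_\Omega(x,x')=0$ for some $x'\neq x$. It is $\Gamma$-invariant. The set $\Omega$ lies in the Fatou set of the loxodromic automorphism $a$, and inclusions do not increase the Kobayashi pseudo-distance. Theorem 1.2 therefore gives $Z\subset\mathrm{CP}(a)$. If $Z$ were non-empty, its closure would contain $\Lambda$ by (2), so $\Lambda$ would lie in the curve $\mathrm{CP}(a)$. This contradicts Proposition 4.2.

The remaining assertions are those of Proposition 4.1. ∎

*Proof of the corollary.* By Proposition 4.1, each orbit meets $D_0$ at most once. So no orbit is dense, and two disjoint balls in $D_0$ with real centers have disjoint saturations. These saturations have positive measure both in $X(\mathbf C)$ and in $X(\mathbf R)$.

The surface $S$ contains the skew lines $\{x=z=0\}$ and $\{y=w=0\}$, so $X$ is rational over $\mathbf Q$. Hence $X(\mathbf Q)$ is dense in $X(\mathbf R)$ and meets $\Omega$. By Theorem 1, any rational point of $\Omega$ has the required orbit. ∎

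## 6. Stationary measures on the limit set

*Proof of Theorem 2.* The stationary measures on the compact invariant set $\Lambda$ form a non-empty compact convex set. Let $\mu$ be an extreme point; it is ergodic.

Write $\Lambda_c=\Lambda\cap D_c$. Then
$$\Lambda=\Lambda_a\sqcup a(\Lambda_{a^{-1}})=\Lambda_b\sqcup b(\Lambda_{b^{-1}}).$$
An invariant probability measure on $\Lambda$ would give total mass $2$ to the four disjoint sets $\Lambda_c$. So there is none, and $\mu$ is not invariant.

Suppose that $\mu$ has atoms. Those of maximal mass form a finite set. The identity $\mu(\{x\})=\sum_\gamma\nu(\gamma)\mu(\{\gamma^{-1}x\})$ shows that this set is $\Gamma$-invariant, which contradicts the minimality of $\Lambda$.

Thus $\mu$ has no atoms, and distinct irreducible curves meet in sets of measure zero. If some curve had positive mass, the irreducible curves of maximal mass would form a finite set, invariant by the same argument. Their union would meet $\Lambda$, hence contain it by minimality. This contradicts Proposition 4.2, so $\mu$ is Zariski diffuse.

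Finally, let $\nu$ be uniform on the four letters, and let $\gamma_n=c_n\cdots c_1$ be the associated random product. Then $(\gamma_n^{-1})$ is the simple random walk on the $4$-regular tree. Almost surely, the reduced length satisfies $|\gamma_n|/n\to1/2$, and $\gamma_n^{-1}$ converges to a point of $\partial\Gamma$. The law of this point has no atoms.

Fix $x=\iota(\omega)\in\Lambda$. Almost surely the limit point differs from $\omega$, so the number of cancellations in the product $\gamma_n\omega$ stays bounded. By (4.1), each of the remaining letters of $\gamma_n$ contracts by a factor at least $4$. Hence $\|d\gamma_n(x)\|\le C\,4^{-|\gamma_n|}$, with $C$ independent of $n$. Both Lyapunov exponents are therefore at most $-\log2$. ∎

*Remark.* The group $\Gamma$ contains no parabolic element. Our argument does not decide Question 2 for groups which contain one, such as $G$ itself.

## References

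[AL] E. Andersén, L. Lempert, *On the group of holomorphic automorphisms of $\mathbf C^n$*, Invent. Math. 110 (1992).

[BK] E. Bedford, K. Kim, *Dynamics of rational surface automorphisms: rotation domains*, Amer. J. Math. 134 (2012).

[Bl] J. Blanc, *On the inertia group of elliptic curves in the Cremona group of the plane*, Michigan Math. J. 56 (2008).

[BRH] A. Brown, F. Rodriguez Hertz, *Measure rigidity for random dynamics on surfaces and related skew products*, J. Amer. Math. Soc. 30 (2017).

[Ca1] S. Cantat, *Dynamique des automorphismes des surfaces K3*, Acta Math. 187 (2001).

[Ca2] S. Cantat, *Bers and Hénon, Painlevé and Schrödinger*, Duke Math. J. 149 (2009).

[CD1] S. Cantat, R. Dujardin, *Random dynamics on real and complex projective surfaces*, J. reine angew. Math. 802 (2023).

[CD2] S. Cantat, R. Dujardin, *Dynamics of automorphism groups of projective surfaces: classification, examples and outlook*, arXiv:2310.01303.

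[CF] S. Cantat, C. Favre, *Symétries birationnelles des surfaces feuilletées*, J. reine angew. Math. 561 (2003).

[Cao] J. Cao, *Dynamics on projective K3 surfaces: Herman rings*, arXiv:2609.38013.

[FT] S. Filip, V. Tosatti, *Gaps in the support of canonical currents on projective K3 surfaces*, arXiv:2302.08633.

[Fo] F. Forstnerič, *Stein manifolds and holomorphic mappings*, 2nd ed., Springer, 2017.

[Gh] É. Ghys, *Sur les groupes engendrés par des difféomorphismes proches de l'identité*, Bol. Soc. Brasil. Mat. 24 (1993).

[Gi] M. Gizatullin, *Rational $G$-surfaces*, Izv. Akad. Nauk SSSR Ser. Mat. 44 (1980).

[Le] J. Lesieutre, *Tri-Coble surfaces and their automorphisms*, J. Mod. Dyn. 17 (2021).

[LR] F. Loray, J. Rebelo, *Minimal, rigid foliations by curves on $\mathbb{CP}^n$*, J. Eur. Math. Soc. 5 (2003).

[McM1] C. McMullen, *Dynamics on K3 surfaces: Salem numbers and Siegel disks*, J. reine angew. Math. 545 (2002).

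[McM2] C. McMullen, *Dynamics on blowups of the projective plane*, Publ. Math. IHÉS 105 (2007).

[Mo] A. Moncet, *Géométrie et dynamique sur les surfaces algébriques réelles*, thesis, Université de Rennes 1, 2012, arXiv:1207.0390.

[Na] I. Nakai, *Separatrices for non solvable dynamics on $\mathbf C,0$*, Ann. Inst. Fourier 44 (1994).

[RR] J. Rebelo, R. Roeder, *Dynamics of groups of birational automorphisms of cubic surfaces and Fatou/Julia decomposition for Painlevé 6*, preprint, 2021.

[Ro] M. Roda, *Classifying hyperbolic ergodic stationary measures on compact complex surfaces with large automorphism groups*, arXiv:2410.18350.
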